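# A first-order transition and an expansion in $d^{-1}$ for lattice gauge theory on $\mathbb Z^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Wilson's lattice gauge theory on $\mathbb Z^d$ has a first-order phase transition when $d$ is large, asymptotically at the coupling predicted by mean-field theory. This holds for every non-trivial compact gauge group, including $SU(2)$ and $SU(3)$. Below the transition, the mean plaquette has an asymptotic expansion to all orders in $d^{-1}$.

## 1. Main results

We consider Wilson's lattice gauge theory [23]. The gauge group $G$ is a closed subgroup of $U(N)$ whose Haar probability measure obeys $\int_G U\,dU=0$. This includes $\mathbb Z_2$, $U(1)$, $SU(N)$ for $N\ge2$, and the image of any compact group under a non-trivial irreducible representation.

Let $E$ be the set of links of the torus $(\mathbb Z/L\mathbb Z)^d$, where $L\ge 8$ is a multiple of $4$. A configuration assigns $U_{xy}=U_{yx}^{-1}\in G$ to each link. For a plaquette $p$, let $W_p$ be the real part of the trace of the product of the link variables around $p$. Each link lies in $n=2(d-1)$ plaquettes, and we write the inverse coupling as $\beta=b/n$. The Gibbs measure and the free energy are
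$$
d\mu=\frac1{Z(b)}\exp\Big(\beta\sum_pW_p\Big)\prod_{e\in E}dU_e,\qquad f_d(b)=\lim_{L\to\infty}\frac{\log Z(b)}{|E|}.
$$
The function $f_d$ is convex. We write $w_d^\pm(b)=4f_d'(b\pm)$ for its normalised one-sided derivatives. Where they agree, their value is the infinite-volume mean of $W_p$. Where they differ, there is a *first-order transition*.

For $N\times N$ matrices, let $\langle h,u\rangle=\operatorname{Re}\operatorname{tr}(hu^*)$, $|u|^2=\langle u,u\rangle$ and $\|u\|_4^4=\operatorname{tr}(uu^*uu^*)$. Mean-field theory is described by
$$
\Lambda(h)=\log\int_Ge^{\langle h,U\rangle}dU,\qquad I(u)=\sup_h\,[\langle h,u\rangle-\Lambda(h)],\qquad f_\infty(b)=\sup_u\Big[\frac b4\|u\|_4^4-I(u)\Big].
$$
The function $I$ is lower semicontinuous, is infinite off the convex hull of $G$, and is finite at some $u\ne0$. Since $\nabla\Lambda(0)=0$ and $\nabla^2\Lambda\le N$,
$$
I(u)\ge\frac{|u|^2}{2N}\ge\frac{\|u\|_4^2}{2N}.\tag{1.1}
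$$
Hence the infimum
$$
b_*=\inf_{u\ne0}\frac{4I(u)}{\|u\|_4^4}\in(0,\infty)
$$
is attained on a compact set that does not contain $0$. Let $w_*>0$ be the least value of $\|u\|_4^4$ on this set. Then
$$
f_\infty(b)=0\quad(0\le b\le b_*),\qquad f_\infty(b)\ge\tfrac14w_*(b-b_*)\quad(b\ge b_*).\tag{1.2}
$$
For $G=\mathbb Z_2$, for example, $b_*\approx2.755$.

Our main results are the following two theorems.

**Theorem 1.1.** *Let $b_c=b_c(d)=\sup\{b\ge0:w_d^-(b)\le w_*/2\}$. As $d\to\infty$,*

*(i) $b_c=b_*+O(d^{-1}\log^2d)$;*

*(ii) $w_d^-(b_c)\to0$ and $\liminf w_d^+(b_c)\ge w_*$.*

*In particular, there is a $d_0(G)$ such that for all $d\ge d_0(G)$ the theory has a first-order transition at $\beta=b_c/(2d-2)$.*

**Theorem 1.2.** *There are polynomials $\alpha_i(b)$, depending only on $G$, such that for all $b_1<b_*$ and $M\ge1$,*
$$
w_d^\pm(b)=\sum_{i=1}^M\alpha_i(b)\,n^{-i}+O(n^{-M-1})\qquad\text{as }d\to\infty,
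$$
*uniformly in $0<b\le b_1$. The constant in the error term depends on $G$, $b_1$ and $M$.*

**Remark.** By Theorem 1.1, the expansion fails for every $b>b_*$, so its range of validity is sharp. The theorems concern the free energy. We do not prove that $b_c$ is the only transition or that Wilson loops obey a perimeter law above it, and we do not compute $d_0(G)$.

A first-order transition in high dimensions was predicted by Balian, Drouffe and Itzykson [1]. The strong-coupling series at large $d$ was studied in [9], and [10] reviews both subjects. For $SU(2)$, Creutz [8] observed a transition numerically in five dimensions.

Rigorously, the strong-coupling series converges for small $b$ [19]; see also [21]. Transitions are known for $\mathbb Z_2$ [22], for the Villain $U(1)$ theory in four dimensions [14, 13], and for non-abelian groups on lattices of fixed temporal extent [5]. First-order transitions have been proved for Potts gauge theories with many states [18] and for sufficiently nonlinear actions [11]. We know of no earlier proof, in any dimension, of a first-order transition for the Wilson action with group $\mathbb Z_2$, $U(1)$, $SU(2)$ or $SU(3)$. For the last two groups we know of no earlier proof of a transition of any kind on $\mathbb Z^d$.

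The closest analogue of Theorem 1.1 is the theorem of Biskup and Chayes [4] for spin systems. It rests on an infrared bound, which is not available here. The difficulty is that an interface normal to a coordinate axis costs only a fraction $d^{-1}$ of the bulk free energy. This is smaller than the error in the mean-field approximation.

Our expansion draws on the work of van der Hofstad and Slade [17] on percolation critical values. They sort the contributions to an expansion by the set of coordinate directions explored. Symmetry then reduces the problem to boundedly many directions, and the dimension survives only in counting factors. Section 5 applies this idea directly to prove Theorem 1.2. For Theorem 1.1, Section 4 removes, one at a time, the directions on which an inhomogeneous coupling depends. As a result, the mean-field error is paid only on the interfaces.

Several other ideas are borrowed. The folding in Section 4 adapts arguments of Hatami [16] and of Conlon and Lee [7] for graph norms. The conclusion in Section 2 follows Kotecký and Shlosman [18]. Hadas and Peled [15] have combined estimates on high-dimensional tori with the chessboard estimate for the hard-core model. Mean-field bounds for spin systems of large degree appear in [2], the random exposure in Lemma 3.3 is in the style of [20], and Lemma 5.1 uses Stein's method as in [6].

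Throughout, $d$ is large and
$$
\delta=d^{-1}\log^2d .
$$
Constants $C$ may depend on $G$ and on the fixed parameters $\varepsilon,b_1,J,k$ below, but never on $d$ or $L$. We write $\nu F$ for an expectation and $\mathrm{KL}$ for relative entropy.

## 2. Application of the chessboard estimate

Theorem 1.1 follows from two propositions. The first is proved in Section 3.

**Proposition 2.1.** *For $0\le b\le2b_*$,*
$$
f_\infty(b)\le|E|^{-1}\log Z(b)\le f_\infty(b)+C\delta .
$$

**Definition 2.2.** Fix $0<\varepsilon\le w_*/10$.

(i) A *block* is a translate of $\{0,1,2\}^d$ by a vector in $2\mathbb Z^d$.

(ii) The *energy* of a unit cube is the average of $W_p$ over its plaquettes. The energy of a block, or of one of its $2d$ faces, is the average energy of its unit cubes, of dimension $d$ or $d-1$ respectively.

(iii) A block is *low* if its energy and the energies of all its faces are at most $3\varepsilon$. It is *high* if they are all at least $w_*-3\varepsilon$. Otherwise it is *bad*.

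The second proposition is proved in Section 6.

**Proposition 2.3.** *There are an open interval $\mathcal I\ni b_*$ and a $d_1$, depending on $G$ and $\varepsilon$, such that for $b\in\mathcal I$, $d\ge d_1$ and $L\ge d^5$,*
$$
\mu(\text{all blocks are bad})\le\exp(-d^{-20}|E|).
$$

No plaquette crosses a plane $x_i\in2\mathbb Z$, so $\mu$ is reflection positive in these planes. Badness is invariant under the symmetries of a block. The chessboard estimate [12, 3] therefore states that, for any $k$ distinct blocks,
$$
\mu(\text{these $k$ blocks are bad})\le\mu(\text{all blocks are bad})^{k(2/L)^d}.\tag{2.1}
$$

*Proof of Theorem 1.1 assuming Propositions 2.1 and 2.3.* (i) If $b_c<b_*$, then $f_d'\ge w_*/8$ almost everywhere on $(b_c,b_*)$. Since $0\le f_d\le C\delta$ on $[0,b_*]$, this gives $b_*-b_c\le C\delta$. If $b_c>b_*$, let $b=\min\{b_c,2b_*\}$. By (1.2) and Proposition 2.1,
$$
\tfrac14w_*(b-b_*)\le f_d(b)\le C\delta+\tfrac18w_*(b-b_*).
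$$
Hence $b_c-b_*\le C\delta$.

(ii) Let $b\in\mathcal I$ and $\varrho=\exp(-2^dd^{-19})$. By (2.1), any $k$ given blocks are all bad with probability at most $\varrho^k$. Say that two blocks *agree* if both are low or both are high. Two blocks that share a face and are not bad must agree.

The blocks in a two-dimensional coordinate plane form a square grid, if we ignore the periodic identification. Suppose that two blocks of this grid do not agree. Then one of them is bad, or they are separated by a $*$-connected set of $k\ge1$ bad blocks that passes within distance $k$ of one of them. There are at most $C^k$ such sets, so the probability of disagreement is at most $C\varrho$. Any two blocks of the torus are joined by at most $d$ moves within such planes, so they disagree with probability at most $Cd\varrho$.

By Markov's inequality, with probability at least $\frac12$, either all but a fraction $Cd\varrho$ of the blocks are low, or all but this fraction are high. The average block energy is the average $\overline W$ of $W_p$ over the torus, and $|W_p|\le N$. So for large $d$ and all $L\ge d^5$,
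$$
\mu\big(\overline W\notin(4\varepsilon,w_*-4\varepsilon)\big)\ge\tfrac12 .
$$
If $f_d$ is differentiable at $b$, the exponential Chebyshev inequality shows that $\overline W\to4f_d'(b)$ in probability as $L\to\infty$. Thus $4f_d'(b)\notin(4\varepsilon,w_*-4\varepsilon)$.

By (i), $b_c\in\mathcal I$ for large $d$. Letting $b\to b_c$ from each side through points of differentiability gives $0\le w_d^-(b_c)\le4\varepsilon$ and $w_d^+(b_c)\ge w_*-4\varepsilon$. Since $\varepsilon$ is arbitrary, this proves (ii). ∎

## 3. The local fields

In this section the couplings $\beta_p\in[0,4b_*/n]$ may depend on $p$. We write $H=\sum_p\beta_pW_p$, and let $Z$ and $\mu$ be the corresponding partition function and measure.

For an oriented link $e$ and a plaquette $p\ni e$, let $S_{p,e}$ be the product of the variables along the other three sides of $p$, so that $W_p=\langle S_{p,e},U_e\rangle$. Define
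$$
h_e=\sum_{p\ni e}\beta_pS_{p,e},\qquad u_e=\nabla\Lambda(h_e),\qquad a_e=\|u_e\|_4^2 .
$$
Under $\mu$, given the other links, $U_e$ has density $e^{\langle h_e,U\rangle-\Lambda(h_e)}$ and mean $u_e$. Reversing $e$ replaces $u_e$ by $u_e^*$ and does not change $a_e$ or $I(u_e)$. Let $\hat W_p$ be obtained from $W_p$ by replacing each $U_e$ by $u_e$. Two links share at most one plaquette, so
$$
|h_e|,|u_e|\le C,\quad\text{and changing one link changes $h_e$ and $u_e$ by at most }C/n.\tag{3.1}
$$

**Definition 3.1.** A probability measure $\nu$ is *nearly Gibbs* if
$$
\big|\nu[F\,(U_e-u_e)]\big|\le n^{-2}\|F\|_\infty
$$
for every link $e$ and every real function $F$ of the links other than $e$ within distance $6$ of $e$.

The measure $\mu$ itself is nearly Gibbs.

**Lemma 3.2.** *Let $\nu$ be nearly Gibbs. Suppose that $|F|\le C$, that $F$ depends only on links within distance $6$ of every link of $p$, and that changing one link changes $F$ by at most $C/n$. Then $|\nu[F(W_p-\hat W_p)]|\le C/n$.*

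*Proof.* Number the oriented sides of $p$ from $1$ to $4$. Then
$$
W_p-\hat W_p=\sum_{k=1}^4\operatorname{Re}\operatorname{tr}\big(u_1\cdots u_{k-1}(U_k-u_k)U_{k+1}\cdots U_4\big).
$$
In the $k$th term, set $U_k$ equal to the identity inside $F$ and $u_1,\dots,u_{k-1}$. By (3.1) this makes an error $O(1/n)$. Definition 3.1 now applies to each matrix entry. ∎

**Lemma 3.3.** *If $\nu$ is nearly Gibbs, then*
$$
\log Z\le\nu\Big[\sum_p\beta_p\hat W_p-\sum_eI(u_e)\Big]+\mathrm{KL}(\nu\|\mu)+C\delta|E|.
$$

*Proof.* Let $\rho$ be product Haar measure, and assume that $\mathrm{KL}(\nu\|\mu)<\infty$. Then
$$
\log Z=\nu H-\mathrm{KL}(\nu\|\rho)+\mathrm{KL}(\nu\|\mu).
$$
By Lemma 3.2 with $F=1$, we may replace $W_p$ by $\hat W_p$ in $\nu H$ at a cost $C|E|/n$. It remains to show that
$$
\mathrm{KL}(\nu\|\rho)\ge\sum_e\nu I(u_e)-C\delta|E|.\tag{3.2}
$$

We expose the directions one at a time. Give each direction $i$ and each link $e$ independent uniform marks $\zeta_i,\zeta_e\in[0,1]$. Order the links by the marks of their directions, and within one direction by their own marks.

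Let $e$ have direction $i$, and put $q=\zeta_i\zeta_e$. Let $p\ni e$ have second direction $j$ and opposite link $e'$. The other three sides of $p$ all precede $e$ exactly when $\zeta_j<\zeta_i$ and $\zeta_{e'}<\zeta_e$. Given $\zeta_i$ and $\zeta_e$, this has probability $q$. Define $\hat h_e=0$ if $q<1/n$, and otherwise
$$
\hat h_e=q^{-1}\sum_{p\ni e}\beta_pS_{p,e}\,\mathbf 1[\text{the other sides of $p$ precede }e].
$$
In the latter case, for a fixed configuration and given $\zeta_i,\zeta_e$, this sum has mean $h_e$. Grouped by $j$, it has $d-1$ independent terms, each with second moment at most $C/(n^2q)$. Since $q$ has density $\log(1/q)$, averaging over all marks gives
$$
\mathbb E|\hat h_e-h_e|^2\le C\,\mathbb E\min\{1,(nq)^{-1}\}\le C\delta.\tag{3.3}
$$

For fixed marks, $\hat h_e$ depends only on links that precede $e$. The chain rule and the variational formula for relative entropy give
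$$
\mathrm{KL}(\nu\|\rho)\ge\sum_e\nu\big[\langle\hat h_e,U_e\rangle-\Lambda(\hat h_e)\big].
$$
Since $|\hat h_e|\le Cn$, Definition 3.1 allows us to replace $U_e$ by $u_e$ at a cost $C/n$ per link. Finally, $I(u_e)=\langle h_e,u_e\rangle-\Lambda(h_e)$ and $\nabla^2\Lambda\le N$ imply that
$$
\langle\hat h_e,u_e\rangle-\Lambda(\hat h_e)\ge I(u_e)-\tfrac N2|\hat h_e-h_e|^2 .
$$
With (3.3), this proves (3.2). ∎

Hölder's inequality for traces gives $\hat W_p\le\prod_{e\in p}a_e^{1/2}$. This is at most $\frac12(a_1a_2+a_3a_4)$ for any pairing of the four sides. Hence, for any two links $e,e'$ of $p$,
$$
\Delta_p:=\frac14\sum_{e''\in p}a_{e''}^2-\hat W_p\ \ge\ \frac14(a_e-a_{e'})^2.\tag{3.4}
$$
Let $\phi_b(u)=f_\infty(b)-\frac b4\|u\|_4^4+I(u)\ge0$. With $\beta=b/n$, we have the identity
$$
\beta\sum_p\hat W_p-\sum_eI(u_e)=|E|f_\infty(b)-\sum_e\phi_b(u_e)-\beta\sum_p\Delta_p.\tag{3.5}
$$

*Proof of Proposition 2.1.* The upper bound follows from (3.5) and Lemma 3.3 with $\nu=\mu$.

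For the lower bound, fix $h$ and let $u=\nabla\Lambda(h)$. Orient each link from its even to its odd endpoint, and give the links independent variables with density $e^{\langle h,U\rangle-\Lambda(h)}$. Each link then has relative entropy $I(u)$, and each $W_p$ has mean $\operatorname{tr}(uu^*uu^*)$. The variational principle gives $|E|^{-1}\log Z\ge Q(u)-I(u)$, where $Q(u)=\frac b4\|u\|_4^4$.

Points of this form suffice. Indeed, given any $v$, take $h=\nabla Q(v)$. The convexity of $Q$ gives
$$
Q(u)-I(u)\ge Q(v)-\langle h,v\rangle+\Lambda(h)\ge Q(v)-I(v).\qquad∎
$$

## 4. Removal of dimensions

### 4.1 Basic concepts

Let $A=\{1,\dots,\lfloor d/2\rfloor\}$ and let $B$ be the set of the remaining directions. We write a vertex as $(x,y)\in\mathbb Z^A\times\mathbb Z^B$, and put $\chi(y)=(-1)^{\sum_jy_j}$. An *$A$-plaquette* is one with both directions in $A$.

A *profile* is a periodic function $t(x,g)\in[-\frac18,\frac18]$ of a vertex $x\in\mathbb Z^A$ and an edge $g$ of $\mathbb Z^B$. It gives the $A$-plaquette $p=p'\times\{y\}$ the coupling
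$$
\beta_p=\frac{\beta}{2|B|}\sum_{g\ni y}\ \prod_{x\in p'}\big(1+\chi(y)\,t(x,g)\big).\tag{4.1}
$$
All other plaquettes have coupling $\beta=b/n$, with $0\le b\le2b_*$. We write $H[t]$, $Z[t]$ and $f[t]$ for the corresponding action, partition function and free energy per link. Deleting the plaquettes that cross the boundary of a period box shows that, for every $L$-periodic profile,
$$
\big|\,|E|^{-1}\log Z[t]-f[t]\,\big|\le C/L.\tag{4.2}
$$
A real number $s$ is regarded as a constant profile. In particular $f[0]=f_d(b)$.

**Lemma 4.1.** *For $|s|\le\frac18$, we have $f[s]\le f[0]+C(s^2+\delta)$.*

*Proof.* Let $\chi_p=\chi(y)$ for an $A$-plaquette at $y$, and $\chi_p=0$ for other plaquettes. Then $\beta_p=\beta(1+4s\chi_p+O(s^2))$. By (3.5) and Lemma 3.3, applied to the Gibbs measure $\mu$ of these couplings,
$$
\log Z[s]\le|E|f_\infty(b)+\beta\,\mu\Big[4s\sum_p\chi_p\hat W_p-\sum_p\Delta_p\Big]+C(s^2+\delta)|E|.
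$$
For a link $e$ at $y$ with direction in $A$, put $\chi_e=\chi(y)$. By the definition of $\Delta_p$,
$$
4s\sum_p\chi_p\hat W_p\le\frac12\sum_p\Delta_p+2(|A|-1)\,s\sum_e\chi_ea_e^2,
$$
where the last sum is over such links. Each of them lies in $2|B|$ plaquettes with second direction in $B$, and in each of these the opposite link has the opposite sign. So (3.4) gives
$$
\Big|\sum_e\chi_ea_e^2\Big|\le\frac C{|B|}\sum_p\Delta_p^{1/2}.
$$
Now $|A|\le|B|$, and $C|s|\Delta_p^{1/2}-\frac12\Delta_p\le C's^2$. The lemma follows because $f_\infty(b)\le f[0]$. ∎

### 4.2 Mirrors

Suppose that $L$ parallel mirrors cut the torus into $L$ slabs. Suppose also that each plaquette cut by a mirror has weight $\exp\langle X,X'\rangle$, where $X$ and $X'$ are matrices computed in the two adjacent slabs. In the real Fock space $\mathcal F$, this weight equals $\langle\Phi(X),\Phi(X')\rangle$, where $\Phi(X)=\bigoplus_mX^{\otimes m}/\sqrt{m!}$.To each mirror, attach the tensor product of $L^2$ of the links lying in it with one copy of $\mathcal F$ for each plaquette that it cuts. Divide each term of the action that lies in a mirror equally between the two adjacent slabs. Integration over the interior variables of slab $k$ then defines a Hilbert–Schmidt operator $T_k$ between the spaces of its two mirrors. By Hölder's inequality for Schatten norms,
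$$
Z=\operatorname{tr}(T_0\cdots T_{L-1})\le\prod_{k}\Big(\operatorname{tr}(T_kT_k^*)^{L/2}\Big)^{1/L}.\tag{4.3}
$$
The $k$th trace on the right is the partition function of $L$ copies of slab $k$, each glued to its mirror image. This is the usual mechanism of reflection positivity [12, 19]. We apply it in two ways.

**Lemma 4.2.** *Fix a direction $i$. Suppose that each plaquette with a side in direction $i$ has coupling $\beta\vartheta(e)\vartheta(e')$, where $e,e'$ are its two sides not in direction $i$. Then $Z\le\prod_kZ_k^{1/L}$, where $Z_k$ is obtained by giving every hyperplane $\{z_i=k'\}$ the couplings and the weights $\vartheta$ of $\{z_i=k\}$.*

*Proof.* Use the mirrors $z_i=k+\frac12$. Write each link in direction $i$ as $U_{z,z+\mathbf e_i}=P_zQ_{z+\mathbf e_i}^{-1}$, with $P$ and $Q$ independent Haar variables. Consider the plaquette with sides $e=(z,z')$ and $e'=e+\mathbf e_i$. Its weight is $\exp\langle X,X'\rangle$, with
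$$
X=\sqrt\beta\,\vartheta(e)P_z^{-1}U_eP_{z'},\qquad X'=\sqrt\beta\,\vartheta(e')Q_{z+\mathbf e_i}^{-1}U_{e'}Q_{z'+\mathbf e_i}.
$$
Now apply (4.3). ∎

Next, let $\xi$ be one of the functions $y_i$, $y_i+y_j$, $y_i-y_j$, with distinct $i,j\in B$. The reflections in the planes $\xi\in\mathbb Z$ are lattice symmetries and preserve $\chi$. Let $\varphi_{\xi,k}$ be the map that folds $\mathbb Z^B$ onto $\{k\le\xi\le k+1\}$ by these reflections. It sends edges to edges, and we put $(t\circ\varphi)(x,g)=t(x,\varphi(g))$. Below, $\operatorname{avg}$ denotes an average over a period.

**Lemma 4.3.** *For every profile $t$, we have $f[t]\le\operatorname{avg}_kf[t\circ\varphi_{\xi,k}]$.*

*Proof.* Use the mirrors $\xi=k$, on a torus whose side is a large multiple of the period of $t$. For $\xi=y_i$ no plaquette is cut. For $\xi=y_i\pm y_j$ only the plaquettes with directions $i,j$ are cut, along a diagonal. Their coupling is $\beta$, so their weight is $\exp\langle X,X'\rangle$, where $X$ and $X'$ are $\sqrt\beta$ times the products along the two halves.

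By (4.1), the action of the $A$-plaquettes is a sum of terms indexed by the edges $g$ of $\mathbb Z^B$. The term of $g$ involves only links at the two endpoints of $g$. We assign it to the slab or mirror that contains $g$.

The $k$th trace in (4.3) is then the partition function of $t\circ\varphi_{\xi,k}$, on a torus of the same volume whose periodic identification may be twisted. The twist affects only a vanishing fraction of the plaquettes. Taking logarithms and letting the side tend to infinity proves the lemma. ∎

### 4.3 The iteration

**Proposition 4.4.** *For every profile $t$, we have $f[t]\le\operatorname{avg}_{x,g}f[t(x,g)]$.*

*Proof.* Regard $t(\cdot,g)$ as a profile that does not depend on the edge variable. We first show that
$$
\Psi(t):=f[t]-\operatorname{avg}_gf[t(\cdot,g)]\le0.\tag{4.4}
$$
An average over the edges of $t\circ\varphi_{\xi,k}$ is an average over slab $k$, with edges in the mirrors counted with weight $\frac12$. Averaging over $k$ restores the average over all edges. Hence Lemma 4.3 gives
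$$
\Psi(t)\le\operatorname{avg}_k\Psi(t\circ\varphi_{\xi,k}).\tag{4.5}
$$

Apply (4.5) with $\xi=y_i$ for each $i\in B$. This reduces (4.4) to the case where $t$ is the pull-back of a function $\tau$ on the edges of the cube $(\mathbb Z/2\mathbb Z)^B$, with values that are functions of $x$. Consider the finite set $\Gamma$ of maps
$$
\gamma(y)=c+\sum_{i\in B}y_i\,\mathbf e_{\pi(i)}\pmod 2,\qquad c\in(\mathbb Z/2\mathbb Z)^B,\quad\pi:B\to B.
$$
These maps send edges of $\mathbb Z^B$ to edges of the cube, and $t=\tau\circ\gamma$ for $c=0$ and $\pi$ the identity. The range of $\pi$ is the set of directions explored by $\gamma$.

Fix $i\ne j$ and let $\varphi=\varphi_{y_i-y_j,k}\circ\varphi_{y_i+y_j,l}$. This map sends the $(i,j)$-plane onto a single edge, preserving parity. The edge has direction $i$ if $k\equiv l\pmod2$, and direction $j$ otherwise. Therefore $\gamma\circ\varphi\in\Gamma$. In the first case $\pi(j)$ is replaced by $\pi(i)$, and in the second $\pi(i)$ is replaced by $\pi(j)$.

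Choose $\gamma\in\Gamma$ to maximise $\Psi(\tau\circ\gamma)$. By two applications of (4.5), each $\gamma\circ\varphi$ is also a maximiser. Keeping $i$ fixed and taking $k=l=0$, we can thus replace $\pi(j)$ by $\pi(i)$ for every $j$ in turn. We arrive at a maximiser that explores only one direction. Its image is a single edge of the cube, so its value of $\Psi$ is zero. This proves (4.4).

It remains to treat a profile $t(x)$ that does not depend on $g$. For $i\in A$, it obeys the hypothesis of Lemma 4.2. We take $\vartheta=(1+\chi(y)t(x))(1+\chi(y)t(x'))$ on the link $\{x,x'\}\times\{y\}$, and $\vartheta=1$ on links with direction in $B$. Applying that lemma for each $i\in A$ gives $f[t]\le\operatorname{avg}_xf[t(x)]$. ∎

Proposition 4.4 and Lemma 4.1 give the estimate that we will use. If $t$ takes values in $\{0,s,-s\}$, then
$$
f[t]-f[0]\le C(s^2+\delta)\operatorname{avg}_{x,g}\mathbf 1[t(x,g)\ne0].\tag{4.6}
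$$
The mean-field error $\delta$ is now multiplied by the density of the perturbation.

## 5. The polynomial

In this section we prove Theorem 1.2. All couplings equal $\beta=b/n$ with $b\le b_1<b_*$, and $\|\cdot\|_{L^k}$ refers to $\mu$.

### 5.1 Small fields

**Lemma 5.1.** *For every $k\ge1$ and every link $e$, we have $\|h_e\|_{L^k}\le Cn^{-1/4}$.*

*Proof.* Fix a vertex $z$, orient the links at $z$ away from $z$, and let
$$
R=\frac1{2d}\sum_{e\ni z}\langle h_e,U_e\rangle=\frac\beta d\sum_{p\ni z}W_p .
$$
Let $\theta=(b_*/b_1)^{1/4}>1$. Give $z$ the weight $\theta$ and all other vertices the weight $1$, and multiply each coupling by the weights of its four corners. Lemma 4.2, applied in every direction, and Proposition 2.1 give
$$
\mu\, e^{(\theta-1)dR}\le\big(Z(b\theta^4)/Z(b)\big)^{1/L^d}\le e^{Cd\delta}.
$$
Hence $\|\max\{R,0\}\|_{L^k}\le C\delta$.

Next consider a sum $D=\sum_{e\ni z}\langle K_e,U_e-u_e\rangle$. Suppose that $|K_e|\le C/n$, that $K_e$ does not depend on $U_e$, and that $K_e$ changes by $O(n^{-2})$ when another link at $z$ is changed. By (3.1), $D$ differs by $O(1/n)$ from the value $D_e$ obtained by setting $U_e$ equal to the identity. Since $u_e$ is the conditional mean of $U_e$,
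$$
\mu D^{2k}=\sum_{e\ni z}\mu\big[\langle K_e,U_e-u_e\rangle(D^{2k-1}-D_e^{2k-1})\big]\le\frac Cn\,\mu\big(|D|+C/n\big)^{2k-2}.
$$
By induction, $\|D\|_{L^k}\le Cn^{-1/2}$ for every $k$.

We first take $K_e=h_e/(2d)$. By (1.1) and $\Lambda\ge0$, we have $\langle h_e,u_e\rangle\ge I(u_e)\ge|u_e|^2/(2N)$. Therefore
$$
\frac1{2d}\sum_{e\ni z}|u_e|^2\le2N(R-D).
$$
It follows that the average of $|u_e|$ over $e\ni z$ has $L^k$ norm at most $Cn^{-1/4}$.

Now fix $e\ni z$. We can write $h_e=\beta\sum_{e'}U_{e'}V_{e'}$, where $e'$ runs over the links at $z$ orthogonal to $e$, and $V_{e'}\in G$ involves no link at $z$. Each real coordinate of $\beta\sum_{e'}(U_{e'}-u_{e'})V_{e'}$ is a sum of the form $D$. The remaining part $\beta\sum_{e'}u_{e'}V_{e'}$ is bounded by a multiple of the average just estimated. ∎

**Lemma 5.2.** *Suppose that $\int F\,dU_e=0$ for each of $J$ distinct links $e$. Then $|\mu F|\le C\|F\|_\infty n^{-J/4}$.*

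*Proof.* Condition on all other links. The conditional density of the $J$ links is proportional to
$$
\prod_ee^{\langle h'_e,U_e\rangle}\prod_pe^{\beta W_p}.
$$
Here $p$ runs over the boundedly many plaquettes that contain at least two of these links, and $h_e'=h_e+O(1/n)$ depends only on the conditioning. The normalising constant is bounded below.

Write each factor as $1+(e^{(\cdot)}-1)$ and expand. A term integrates to zero against $F$ unless each of the $J$ links occurs in one of its factors. A link factor is $O(|h'_e|)$, and a plaquette factor is $O(1/n)$ and involves at most four links. So the conditional expectation of $F$ is at most $C\|F\|_\infty\prod_e(|h_e'|+n^{-1/4})$ in absolute value. The result follows from Lemma 5.1 and Hölder's inequality. ∎

### 5.2 Proof of Theorem 1.2

Fix $J$, and let $L$ be large. Let $\kappa_e$ denote the joint cumulant with respect to Haar measure on $U_e$, with the other links fixed. We take the conditional expectation over $U_e$ and expand it in $h_e$. By Taylor's theorem and Lemma 5.1,
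$$
\mu F=\sum_{m=0}^J\frac{\beta^m}{m!}\sum_{p_1,\dots,p_m\ni e}\mu\big[\kappa_e(F,W_{p_1},\dots,W_{p_m})\big]+O\big(\|F\|_\infty n^{-J/4}\big).\tag{5.1}
$$

We iterate (5.1), starting with $F=W_{p_0}$ for a fixed plaquette $p_0$, whose four links are declared *active*. At each step we average (5.1) uniformly over the active links $e$. In the term indexed by $p_1,\dots,p_m$, the links of these plaquettes become active, and then $e$ is made inactive. Thus $F$ always depends only on active links.

A sequence of such choices is a *history*, and its *order* is the number of plaquettes added. We stop when no link is active or when the order exceeds $J$. The order is then at most $2J$. The number of steps and $\|F\|_\infty$ are bounded in terms of $J$ and $G$. Each added plaquette has $n$ choices and carries a factor $b/n$, so the total weight of the histories is bounded. The errors from (5.1) therefore sum to $O(n^{-J/4})$.

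We first bound the histories of order $j>J$. Call an added plaquette *fresh* if it uses a direction not explored by $p_0$ or by any earlier plaquette. At each addition, only boundedly many choices are not fresh. So the histories with at least $J/10$ plaquettes that are not fresh contribute $O(n^{-J/10})$.

Consider any other history of order $j>J$. Each fresh plaquette contains the link being integrated and three links that have not occurred before. This gives at least $3j-3J/10$ new links. We discard those that lie in a later plaquette that is not fresh, of which there are at most $4J/10$. We also discard those integrated at a step with $m\ge1$, of which there are at most $j$. More than $J$ links remain, and each lies in exactly one plaquette of the history.

Cumulants are multilinear, so $F$ is linear in each remaining link variable from the time it first occurs. If one of them is integrated at a step with $m=0$, the term vanishes. Otherwise Lemma 5.2 applies to the final $F$. These histories therefore contribute $O(n^{-J/4})$.

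In the histories of order $j\le J$, no link is active at the end, and $F$ is a constant. Hence
$$
\mu W_{p_0}=\sum_{j=0}^Jc_j(d)\beta^j+O(n^{-J/10}),\tag{5.2}
$$
where $c_j(d)\beta^j$ is the sum over these histories of order $j$.

We now count dimensions as in [17]. A history of order $j$ explores at most $j$ directions other than those of $p_0$. Its value does not depend on the ambient dimension, and it is unchanged when these directions are permuted. So there are constants $c_{j,m}$, independent of $d$ and $L$, such that
$$
c_j(d)=\sum_{m=0}^j\binom{d-2}{m}c_{j,m}.
$$
Since $d-2=n/2-1$ and $\beta=b/n$, the sum in (5.2) is a polynomial in $b$ and $n^{-1}$.

Letting $L\to\infty$ gives (5.2) for $4f_d'(b)$ at points of differentiability. It then holds for $w_d^\pm(b)$ by taking one-sided limits, with $b_1$ slightly increased. We choose $J=10(M+1)$. By the uniqueness of asymptotic expansions, the coefficient $\alpha_i(b)$ of $n^{-i}$ does not depend on $M\ge i$. Finally, $\alpha_0=0$, because convexity and Proposition 2.1 give $0\le w_d^\pm(b)\le C\delta$. ∎

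## 6. Proof of the block estimate

In this section we prove Proposition 2.3, and so complete the proof of Theorem 1.1.

### 6.1 Preliminaries

The function $\phi_{b_*}$ is lower semicontinuous, and it is positive on the compact set $\{\varepsilon\le\|u\|_4^4\le w_*-\varepsilon\}$. So we can choose an open interval $\mathcal I\subset(b_*/2,2b_*)$ containing $b_*$, and a $c>0$, such that $\phi_b\ge c$ on this set for all $b\in\mathcal I$.

Suppose that the bound of Proposition 2.3 fails for some $b\in\mathcal I$ and $L\ge d^5$. We will reach a contradiction when $d$ is large. Let $\nu_0$ be $\mu$ conditioned on all blocks being bad, and let $\nu$ be the average of $\nu_0$ over all translations. The measure $\nu_0$ is invariant under $2\mathbb Z^d$ and under the symmetries of a block, so $\nu$ is invariant under all lattice symmetries. By convexity,
$$
\mathrm{KL}(\nu\|\mu)\le\mathrm{KL}(\nu_0\|\mu)\le d^{-20}|E|.\tag{6.1}
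$$

**Lemma 6.1.** *The measure $\nu$ is nearly Gibbs.*

*Proof.* Fix $e$ and $F$ as in Definition 3.1. Choose greedily a set $\mathcal S$ of at least $L^d(2d+1)^{-8}$ translates of $e$, whose base points are at mutual distance greater than $8$. Under $\mu$, these links are independent given the links outside $\mathcal S$. By the chain rule and superadditivity, the relative entropies of their individual conditional laws under $\nu$, with respect to those under $\mu$, have total expectation at most $d^{-20}|E|$.

The translates of $F$ depend only on links outside $\mathcal S$. Pinsker's inequality and translation invariance therefore give
$$
|\nu[F(U_e-u_e)]|\le C\|F\|_\infty\big(d^{-20}|E|/|\mathcal S|\big)^{1/2}\le n^{-2}\|F\|_\infty.\qquad∎
$$

We combine Lemma 3.3, (3.5), (6.1) and the lower bound of Proposition 2.1. By the symmetry of $\nu$, for every link $e$ and plaquette $p$,
$$
\nu\big(\varepsilon\le a_e^2\le w_*-\varepsilon\big)\le C\delta,\qquad\nu\Delta_p\le C\delta.\tag{6.2}
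$$

**Lemma 6.2.** *Let $X$ be the average of $W_p$ over a set of at least $d^2/4$ plaquettes containing a vertex $z$. If the link $e$ is within distance $\ell\ge1$ of $z$, then $\nu(X-a_e^2)^2\le C\ell^2\delta$.*

*Proof.* Let $\hat X$ be the corresponding average of $\hat W_p$. By (3.1), changing one link changes $X-\hat X$ by $O(1/n)$. Applying Lemma 3.2 with $F=X-\hat X$, and averaging over $p$, gives $\nu(X-\hat X)^2\le C/n$.

By (6.2), $\hat W_p$ differs from $\frac14\sum_{e'\in p}a_{e'}^2$ by $O(\sqrt\delta)$ in $L^2(\nu)$. Each such $e'$ is joined to $e$ by a chain of $O(\ell)$ links in which consecutive links share a plaquette. By (3.4) and (6.2), each step of the chain changes $a^2$ by $O(\sqrt\delta)$ in $L^2(\nu)$. The triangle inequality completes the proof. ∎

### 6.2 The interfaces

Let $r=\lceil3\log_2d\rceil$. The *cell* at $z$ is the cube $z+\{0,1\}^r$ spanned by the first $r$ directions, which belong to $A$. Let $X_z$ be the average of $W_p$ over the $m_A=2|A|(|A|-1)$ $A$-plaquettes containing $z$. Let $Y_z$ be the average of $X_{z'}$ over the cell at $z$. By Lemma 6.2 and (6.2), for any link $e\ni z$,
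$$
\nu(Y_z-a_e^2)^2\le Cr^2\delta,\qquad\nu(2\varepsilon<Y_z<w_*-2\varepsilon)\le Cr^2\delta.\tag{6.3}
$$

**Lemma 6.3.** *There is a $\lambda\in[0.4w_*,0.6w_*]$ such that the labels $\sigma_z=\mathbf 1[Y_z>\lambda]$ obey*
$$
\omega:=\nu(\sigma_0\ne\sigma_{\mathbf e_j})\le Cr^2\delta^{3/2}\qquad(j\in B).
$$

*Proof.* By symmetry, $\omega$ does not depend on $j\in B$. Let $s=\sqrt\delta$ and $\eta=K\sqrt\delta$, where the constant $K$ is fixed below. Put
$$
\omega_\eta=\nu\big(\sigma_0\ne\sigma_{\mathbf e_j},\ |Y_0-Y_{\mathbf e_j}|\le\eta\big).
$$
By (6.3), the integral of $\omega_\eta$ over $\lambda\in[0.4w_*,0.6w_*]$ is at most $C\eta r^2\delta$. We choose $\lambda$ so that $\omega_\eta\le C\eta r^2\delta$.

Tile the torus by cells. Let $\tau$ be any $\{0,1\}$-valued function that is constant on the tiles, and define the profile
$$
t^\tau(x,g)=s\big(\tau(x,y)-\tau(x,y')\big),\qquad g=\{y,y'\},\quad\chi(y)=1 .
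$$
Let $\Omega(\tau)$ be the fraction of pairs $(x,g)$ with $t^\tau(x,g)\ne0$. By (4.2) and (4.6),
$$
\mu\exp\big(H[t^\tau]-H[0]-C\delta\,\Omega(\tau)|E|\big)\le e^{C|E|/L}.
$$
There are at most $\exp(d^{-4}|E|)$ choices of $\tau$. By summing over them, we may let $\tau$ depend on the configuration, at the cost of this factor. We take $\tau$ on each tile to be the label $\sigma$ of that cell, so that $\nu\Omega(\tau)=\omega$. The entropy inequality $\nu F\le\mathrm{KL}(\nu\|\mu)+\log\mu e^F$ and (6.1) now give
$$
|E|^{-1}\nu\big(H[t^\tau]-H[0]\big)\le C\delta\omega+Cd^{-4}.\tag{6.4}
$$

For a lower bound, we expand the product in (4.1). With $\kappa=\beta m_A/(2d)$, which is bounded above and away from zero, we obtain
$$
|E|^{-1}\big(H[t]-H[0]\big)\ge\kappa\operatorname{avg}_{x,g}\big[t(x,g)(X_{(x,y)}-X_{(x,y')})-Ct(x,g)^2\big].
$$
The profile $t^\tau$ is constant as $x$ ranges over a tile, so $X$ may be replaced by the value of $Y$ on that tile. The first term is then $s$ times the absolute difference of these two values if the labels differ, and is zero otherwise. The left side of (6.4) is therefore at least $\kappa[s\eta(\omega-\omega_\eta)-Cs^2\omega]$. Hence
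$$
K\delta(\omega-\omega_\eta)\le C_1\delta\omega+C_1d^{-4},
$$
with $C_1$ independent of $K$ and $\lambda$. Taking $K=2C_1$ gives
$$
\omega\le2\omega_\eta+d^{-4}\delta^{-1}\le Cr^2\delta^{3/2}.\qquad∎
$$

In particular, $d\omega\to0$ as $d\to\infty$.

### 6.3 Proof of Proposition 2.3

Choose a permutation of the directions that maps $A$ into $B$. Let $Y'$ and $\sigma'$ be the images of $Y$ and $\sigma$ under it. By symmetry, (6.3) holds for $Y'$, and Lemma 6.3 holds for $\sigma'$ in every direction $j\in A$.

A *flag* is a unit $d$-cube with a marked corner $z$. Its value is the average of $W_p$ over the $\binom d2$ plaquettes of the cube that contain $z$. A number is called *low* if it is at most $2\varepsilon$, and *high* if it is at least $w_*-2\varepsilon$. By (6.2), (6.3) and Lemma 6.2, the following holds for each flag outside an event of $\nu$-probability $Cr^2\delta$:
$$
\text{the value of the flag, $Y_z$ and $Y_z'$ are all low or all high.}\tag{6.5}
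$$

Sample a configuration from $\nu_0$. Independently, choose two uniform flags of the block $\{0,1,2\}^d$, with corners $z$ and $z'$. A uniform flag of the block is uniform among all flags modulo $2\mathbb Z^d$. The coordinates of $z$ and $z'$ are independent, each with law $(\frac14,\frac12,\frac14)$ on $\{0,1,2\}$. So any vertex formed by taking each coordinate from $z$ or from $z'$ is uniform modulo $2\mathbb Z^d$. Averages of $\nu_0$ over such positions are expectations under $\nu$.

We move from $z$ to $z'$ by changing one coordinate at a time. We first change the coordinates in $B$, arriving at a vertex $z''$, and then those in $A$. Each change uses at most two edges, on a line that is uniform modulo $2\mathbb Z^d$. Hence, outside an event of probability $2d\omega$,
$$
\sigma_z=\sigma_{z''}\qquad\text{and}\qquad\sigma'_{z''}=\sigma'_{z'} .
$$
We apply (6.5) at $z$, $z''$ and $z'$. It follows that the two flags are both low or both high, with probability at least $1-2d\omega-Cr^2\delta=1-o(1)$.

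Consequently, there is a configuration in which the block is bad, and in which either a fraction $1-o(1)$ of its flags are low or this fraction are high.

The energy of the block is the average value of its flags. For each face, the flags with corner in that face make up a quarter of all flags, and their average value is the energy of the face up to $O(1/d)$. All values are bounded by $N$. So for large $d$, the energies of the block and of its faces are all at most $3\varepsilon$, or all at least $w_*-3\varepsilon$. The block is therefore not bad, which is a contradiction. ∎

## References

1. R. Balian, J.-M. Drouffe and C. Itzykson. Gauge fields on a lattice. I. General outlook. *Phys. Rev. D* **10** (1974).
2. A. Basak and S. Mukherjee. Universality of the mean-field for the Potts model. *Probab. Theory Related Fields* **168** (2017).
3. M. Biskup. Reflection positivity and phase transitions in lattice spin models. In *Methods of Contemporary Mathematical Statistical Physics*, Lecture Notes in Math. **1970** (2009).
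4. M. Biskup and L. Chayes. Rigorous analysis of discontinuous phase transitions via mean-field bounds. *Commun. Math. Phys.* **238** (2003).
5. C. Borgs and E. Seiler. Lattice Yang–Mills theory at nonzero temperature and the confinement problem. *Commun. Math. Phys.* **91** (1983).
6. S. Chatterjee. Stein's method for concentration inequalities. *Probab. Theory Related Fields* **138** (2007).
7. D. Conlon and J. Lee. Finite reflection groups and graph norms. *Adv. Math.* **315** (2017).
8. M. Creutz. Confinement and the critical dimensionality of space-time. *Phys. Rev. Lett.* **43** (1979).
9. J.-M. Drouffe, G. Parisi and N. Sourlas. Strong coupling phase in lattice gauge theories at large dimension. *Nucl. Phys. B* **161** (1979).
10. J.-M. Drouffe and J.-B. Zuber. Strong coupling and mean field methods in lattice gauge theories. *Phys. Rep.* **102** (1983).
11. A.C.D. van Enter and S.B. Shlosman. Provable first-order transitions for nonlinear vector and gauge models with continuous symmetries. *Commun. Math. Phys.* **255** (2005).
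12. J. Fröhlich, R. Israel, E.H. Lieb and B. Simon. Phase transitions and reflection positivity. I. *Commun. Math. Phys.* **62** (1978).
13. J. Fröhlich and T. Spencer. Massless phases and symmetry restoration in abelian gauge theories and spin systems. *Commun. Math. Phys.* **83** (1982).
14. A.H. Guth. Existence proof of a nonconfining phase in four-dimensional U(1) lattice gauge theory. *Phys. Rev. D* **21** (1980).
15. D. Hadas and R. Peled. On the critical fugacity of the hard-core model on regular bipartite graphs. arXiv:2603.27144 (2026).
16. H. Hatami. Graph norms and Sidorenko's conjecture. *Israel J. Math.* **175** (2010).
17. R. van der Hofstad and G. Slade. Asymptotic expansions in $n^{-1}$ for percolation critical values on the $n$-cube and $\mathbb Z^n$. *Random Structures Algorithms* **27** (2005).
18. R. Kotecký and S.B. Shlosman. First-order phase transitions in large entropy lattice models. *Commun. Math. Phys.* **83** (1982).
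19. K. Osterwalder and E. Seiler. Gauge field theories on a lattice. *Ann. Physics* **110** (1978).
20. J. Radhakrishnan. An entropy proof of Bregman's theorem. *J. Combin. Theory Ser. A* **77** (1997).
21. H. Shen, R. Zhu and X. Zhu. A stochastic analysis approach to lattice Yang–Mills at strong coupling. *Commun. Math. Phys.* **400** (2023).
22. F.J. Wegner. Duality in generalized Ising models and phase transitions without local order parameters. *J. Math. Phys.* **12** (1971).
23. K.G. Wilson. Confinement of quarks. *Phys. Rev. D* **10** (1974).
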